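\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[top=3.5cm,bottom=3.5cm,left=3cm,right=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathrm{A}}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Logarithmic growth of Sobolev norms on flat tori]{Optimal logarithmic growth of Sobolev norms for time-dependent Schr\"odinger equations on flat tori}
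\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the linear Schr\"odinger equation with a real time-dependent potential on an arbitrary flat torus of dimension $d$. For analytic potentials of any size, we prove that the $H^s$-norms grow at most like $(\log t)^{(d+1)s}$. Logarithmic bounds were known on the circle, and for small quasi-periodic potentials in dimension two. For potentials that are Gevrey of order $\alpha$ in space and $\beta\geq2\alpha$ in time, we show that the maximal growth is exactly $(\log t)^{((d-1)\alpha+\beta)s}$, on every torus. For potentials that are smooth in space and have $r$ bounded time derivatives, the optimal power of $t$ is $s/(r+1)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivations}
How fast can a regular forcing drive a Schr\"odinger wave on a compact domain towards high frequencies? The basic model for this question is
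\begin{equation}\tag{LS}\label{eq:ls}
i\partial_tu+\operatorname{div}(\A\nabla)u=V(t,x)u\,,\qquad (t,x)\in\R\times\T^d\,,
\end{equation}
where $\T^d=\R^d/(2\pi\Z)^d$ and $V$ is real-valued. The constant matrix $\A$ is symmetric and positive definite, and every flat torus corresponds to such a matrix. The $L^2$-norm is conserved, but the potential can supply energy indefinitely.

Bourgain studied \eqref{eq:ls} as a linear counterpart of the cascade problem for the nonlinear Schr\"odinger equation. He proved in \cite{Bou99b} that if $\A=\operatorname{Id}$ and all derivatives of $V$ are bounded, then the Sobolev norms grow more slowly than any power of $t$. For analytic potentials that are quasi-periodic in time, with a Diophantine frequency, he obtained a logarithmic bound when $d=1$, and when $d=2$ and $V$ is small \cite{Bou99a}. He also showed that logarithmic growth does occur. On the circle, Wang \cite{Wan08} removed the assumption of quasi-periodicity:
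\medskip

\noindent{\it If $d=1$ and $V$ has a bounded analytic extension to a complex strip around $\R\times\T$, then $\|u(t)\|_{H^s}\leq C_s(\log(2+|t|))^{Cs}\|u(0)\|_{H^s}$ for all $s>0$.}
\medskip

These works leave two questions. Does a logarithmic bound hold in every dimension? If so, what is the true power of the logarithm?

Theorem \ref{thm:upper} answers the first question positively, on all flat tori and without smallness or recurrence assumptions on $V$. Together with Theorem \ref{thm:lower}, it answers the second one in the Gevrey classes that respect the scaling of the equation. The optimal exponent is an affine function of the dimension, and it is the same for all tori.

\subsection{Context}
We review the results closest to ours.

\subsubsection{Upper bounds}
The $t^\epsilon$ bound of \cite{Bou99b} was reproved and extended to other manifolds by Delort \cite{Del10}. Berti and Maspero \cite{BM19} proved it on all flat tori, and Bambusi, Langella and Montalto \cite{BLM22} allowed unbounded perturbations.

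Logarithmic bounds were obtained by Fang and Zhang \cite{FZ12} for Gevrey potentials on the circle. Maspero and Robert \cite{MR17} obtained them in an abstract setting, for perturbations analytic in time of operators whose spectral gaps increase. This gap condition holds on the circle but fails on $\T^d$ for $d\geq2$. In these dimensions we know of no logarithmic bound for general analytic potentials.

\subsubsection{Growing solutions}
Besides the examples of Bourgain, we mention Chabert's construction \cite{Cha23} of an unbounded solution on the square torus $\T^2$, with a smooth potential that tends to zero in time. Random potentials are studied in the recent work \cite{HSS26}. For the cubic equation, infinite cascades were constructed on $\R\times\T^d$ in \cite{HPTV15} and on $\T^2$ in the preprint \cite{Che26}.

\subsubsection{Clusters and super-actions}
In higher dimensions, spectral gaps are replaced by a partition of $\Z^d$ into dyadic clusters that are separated in frequency or in energy. At frequency $N$ the separation is $N^{c(d)}$ for some $c(d)>0$. This is due to Bourgain \cite{Bou98} on the square torus and to Berti and Maspero \cite{BM19} in general. It was brought into Birkhoff normal form theory in \cite{BFM24}.

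Our starting point is the use of this partition by Camps and Staffilani \cite{CS24}, who exclude cascades for small localized solutions of the cubic equation on Diophantine waveguides. They do not try to eliminate the quasi-resonant interactions inside a cluster. They keep them as an effective system, and measure the solution with a norm that depends only on the masses of the clusters, the \emph{super-actions}, which this system conserves. We apply this scheme to \eqref{eq:ls}. A related block decomposition appears in the linear setting in \cite{Del10}.

\subsection{Set up and main results}
We denote by $S_V(t)$ the map $u(0)\mapsto u(t)$ defined by \eqref{eq:ls}. The dimension $d\geq1$ and the matrix $\A$ are arbitrary throughout.

\begin{definition}\label{def:classes}
For $\alpha,\beta\geq1$, a real function $V$ on $\R\times\T^d$ belongs to $G^{\alpha,\beta}$ if, for some $C_V>0$,
\[
\|\partial_t^j\partial_x^\gamma V\|_{L^\infty(\R\times\T^d)}\leq C_V^{\,j+|\gamma|+1}(j!)^\beta(|\gamma|!)^\alpha\qquad\text{for all }j\in\N,\ \gamma\in\N^d\,.
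\]
For an integer $r\geq1$, it belongs to $\mathcal C^r$ if $\partial_t^j\partial_x^\gamma V$ is continuous and bounded for all $j\leq r$ and all $\gamma$.
\end{definition}

The class $G^{1,1}$ consists of the potentials with a bounded analytic extension to a strip. It contains the analytic quasi-periodic potentials, whatever their frequency vector.

\begin{theorem}[Logarithmic bound]\label{thm:upper}
Let $V\in G^{\alpha,\beta}$ and $s>0$. There exists $C>0$ such that for all $t\in\R$,
\[
\|S_V(t)\|_{H^s\to H^s}\leq C\big(\log(2+|t|)\big)^{\kappa s}\,,\qquad \kappa:=(d-1)\alpha+\max(\beta,2\alpha)\,.
\]
In particular, $\kappa=d+1$ for analytic potentials.
\end{theorem}

\begin{theorem}[Optimality]\label{thm:lower}
Let $\beta\geq\alpha\geq1$. There exists $V\in G^{\alpha,\beta}$, tending uniformly to zero as $t\to\infty$, such that the solution with $u(0)=1$ satisfies, for all $s>0$ and all $t\geq0$,
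\[
\|u(t)\|_{H^s}\geq c_s\big(\log(2+t)\big)^{((d-1)\alpha+\beta)s}\,,\qquad c_s>0\,.
\]
Hence Theorem \ref{thm:upper} is sharp whenever $\beta\geq2\alpha$.
\end{theorem}

The same method gives the growth allowed by a finite number of time derivatives.

\begin{theorem}[Finite regularity in time]\label{thm:finite}
Let $r\geq1$ be an integer. If $V\in\mathcal C^r$, then for all $s,\epsilon>0$,
\[
\|S_V(t)\|_{H^s\to H^s}\leq C_{s,\epsilon}(1+|t|)^{\frac s{r+1}+\epsilon}\,,\qquad t\in\R\,.
\]
Conversely, there exists $V\in\mathcal C^r$ such that the solution with $u(0)=1$ satisfies $\|u(t)\|_{H^s}\geq c_{s,\epsilon}(1+t)^{\frac s{r+1}-\epsilon}$ for all $s,\epsilon>0$ and $t\geq0$.
\end{theorem}

This has a consequence for large solutions of a nonlinear equation.

\begin{corollary}\label{cor:hartree}
Let $\Phi\in C^\infty(\T^d)$ be real and even, let $s\geq1$, and let $u\in C(\R;H^s)$ solve the Hartree equation
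\[
i\partial_tu+\operatorname{div}(\A\nabla)u=(\Phi*|u|^2)u\,.
\]
Then $\|u(t)\|_{H^s}\leq C_\epsilon(1+|t|)^{\frac s3+\epsilon}$ for all $\epsilon>0$. If $u(0)$ is smooth, $\frac s3$ can be replaced by $\frac{s-1}3$.
\end{corollary}

Some comments are in order.

\begin{remark}
The relation $\beta=2\alpha$ is the one dictated by the equation. If $v$ is a free wave with Gevrey-$\alpha$ data, then $|v|^2\in G^{\alpha,2\alpha}$. In this class the exact rate is $(\log t)^{(d+1)\alpha s}$.

For $\beta<2\alpha$ our two exponents do not match. In particular, for potentials analytic in both variables we prove that the optimal $\kappa$ lies in $[d,d+1]$, but we do not determine it.
\end{remark}

\begin{remark}
The upper bounds also hold on $\R^d$ and on the waveguides $\R^j\times\T^{d-j}$, if $V$ is $(2\pi\Z)^d$-periodic in $x$. Indeed, the Bloch decomposition replaces $\Z^d$ by $\theta+\Z^d$ with $\theta\in[0,1]^d$, and Lemma \ref{lem:cluster} and the arguments that follow it are uniform in $\theta$.
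\end{remark}

\begin{remark}
For the Hartree equation, Sohinger obtained the exponents $\frac s2+\epsilon$ on the circle \cite{Soh11} and $s+\epsilon$ on the square torus $\T^2$ \cite{Soh12}. His results cover rough kernels. Corollary \ref{cor:hartree} requires a smooth kernel but holds in every dimension.
\end{remark}

\subsection{Idea of the proof}
The potential couples the modes $n$ and $n+k$. We fix a final time $t$ and two thresholds $K$ and $W$. They are chosen so that the part of $V$ with space frequency above $K$, or time frequency above $W/2$, has little effect up to time $t$. The other couplings oscillate, unless the eigenvalues of the two modes differ by at most $W$. The couplings that satisfy this last condition define our clusters. As in \cite{CS24}, they form an effective system which conserves the super-actions, and the oscillating couplings are removed by a normal form. Three ingredients make this scheme sharp.
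\medskip

\noindent$-$ The clusters have diameter $O(K^{d-1}(W+K^2))$. We prove this by induction on the rank, keeping track of the covolume of the lattice spanned by the steps so that the losses telescope. This use of covolumes is borrowed from P\"oschel's proof of Nekhoroshev's theorem \cite{Pos93}.
\medskip

\noindent$-$ The normal form is obtained by a single fixed point argument, in a Banach algebra that records space and time frequencies. It loses no regularity and requires only that $W$ be larger than a constant.
\medskip

\noindent$-$ The super-actions are weighted by a function that is both constant on clusters and Lipschitz on $\Z^d$. The remainder then enters only through a commutator. This is why $r+1$, and not $r$, appears in Theorem \ref{thm:finite}.
\medskip

For the lower bounds, we construct a path of admissible couplings that reaches frequency $K^{d-1}W$. We then move the solution along it by weak resonant pulses, a classical device of quantum control (see for instance \cite{Chm12}).

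\subsection{Organization of the paper}
Section \ref{sec:prep} contains the geometry of the clusters and the functional setting. Section \ref{sec:int} treats the three types of interactions. The upper bounds are proved in Section \ref{sec:upper} and the lower bounds in Section \ref{sec:lower}. An elementary approximation lemma is proved in Appendix \ref{app}.

\subsection{Notations}
We write $\N=\{0,1,\dots\}$. Frequencies are measured with the scalar product
\[
\langle\xi,\eta\rangle:=\xi^\intercal\A\eta\,,\qquad|\xi|^2:=\langle\xi,\xi\rangle\,.
\]
Orthogonality and volumes in frequency space refer to it, and $P_E$ is the orthogonal projection onto a subspace $E$. We set $\varphi_n(x)=\e^{in\cdot x}$ and $H_0=-\operatorname{div}(\A\nabla)$, so that $H_0\varphi_n=|n|^2\varphi_n$. For $u=\sum u_n\varphi_n$, we let $\|u\|_{H^s}^2=\sum(1+|n|)^{2s}|u_n|^2$. The resonance function is
\[
\Omega(k,\xi):=|\xi+k|^2-|\xi|^2=2\langle\xi,k\rangle+|k|^2\,.
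\]
Constants may depend on $d$, $\A$, $s$ and the regularity bounds of $V$. They never depend on $K$, $W$ or $t$.

\section{Preparations}\label{sec:prep}

\subsection{Size of the clusters}

\begin{definition}
Let $K,W\geq1$. Two points $\xi$ and $\xi+k$ of $\R^d$ are $(K,W)$-neighbours if
\[
k\in\Z^d\,,\qquad|k|\leq K\,,\qquad|\Omega(k,\xi)|\leq W\,.
\]
A $(K,W)$-chain is a finite sequence whose consecutive points are neighbours. The clusters are the connected components of $\Z^d$ for this symmetric relation.
\end{definition}

\begin{lemma}[Diameter of the clusters]\label{lem:cluster}
There exists $C=C(d,\A)$ such that if $\xi,\xi'\in\R^d$ are joined by a $(K,W)$-chain, then
\[
|\xi-\xi'|\leq CK^{d-1}(W+K^2)\,.
\]
\end{lemma}

\begin{proof}
Let $L=W+K^2$. If a subspace $E$ is spanned by integer vectors, let $\vol(E)$ be the covolume in $E$ of the lattice $E\cap\Z^d$, with $\vol(\{0\})=1$. For a finite connected set $S\subset\R^d$, let $E_S$ be the linear span of $S-S$. It is spanned by integer vectors of length at most $K$, so that
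\begin{equation}\label{eq:had}
\vol(E_S)\leq K^{\dim E_S}\,.
\end{equation}
We prove by induction on $j=\dim E_S$ that
\begin{equation}\label{eq:ind}
|P_{E_S}\xi|\leq(2^j-1)\frac{LK^{j-1}}{\vol(E_S)}\qquad\text{for all }\xi\in S\,.
\end{equation}

This is trivial for $j=0$. Let $j\geq1$, $E=E_S$ and $\xi\in S$. Enumerate $S$, starting from $\xi$, so that each new point is a neighbour of an earlier one. The initial segments of this list are connected, and their dimension increases by at most one at each step. Let $S'$ be the longest initial segment of dimension $j-1$, and let $E'=E_{S'}$. The next point of the list is a neighbour $\eta+k$ of some $\eta\in S'$. Thus
\[
E=E'\oplus\R k\,,\qquad|k|\leq K\,,\qquad|\langle\eta,k\rangle|\leq L\,.
\]
Set $k^\perp=k-P_{E'}k$ and $h=|k^\perp|\in(0,K]$. The lattice $(E'\cap\Z^d)\oplus\Z k$ is contained in $E\cap\Z^d$, hence
\begin{equation}\label{eq:vol}
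\vol(E)\leq h\vol(E')\,.
\end{equation}
Since $\xi-\eta\in E'$, we have
\[
\langle\xi,k^\perp\rangle=\langle\eta,k^\perp\rangle=\langle\eta,k\rangle-\langle P_{E'}\eta,k\rangle\,.
\]
Using $h\leq K$, then the induction hypothesis and \eqref{eq:had} for $S'$, we obtain
\begin{align*}
|P_E\xi|\leq|P_{E'}\xi|+\frac{|\langle\xi,k^\perp\rangle|}h
&\leq\frac{K|P_{E'}\xi|+L+K|P_{E'}\eta|}h\\
&\leq\big(1+2(2^{j-1}-1)\big)\frac{LK^{j-1}}{h\vol(E')}\,.
\end{align*}
By \eqref{eq:vol}, this proves \eqref{eq:ind}.

The Euclidean Gram determinant of independent integer vectors is a positive integer. Hence $\vol(E)\geq c(d,\A)>0$ for every $E$. We conclude by applying \eqref{eq:ind} to the set $S$ of points of the chain, since $\xi-\xi'=P_{E_S}\xi-P_{E_S}\xi'$.
\end{proof}

\subsection{Norms}
We fix $s>0$ and $K,W\geq1$. The \emph{cost} of a finite sequence $n_0,\dots,n_J$ in $\Z^d$ is the sum of $|n_{j+1}-n_j|$ over the indices $j$ for which $n_j$ and $n_{j+1}$ are \emph{not} neighbours. Let $f(n)$ be the infimum of the costs of the sequences going from $0$ to $n$.

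\begin{lemma}\label{lem:height}
The function $f$ is constant on each cluster. Moreover, for all $n,k\in\Z^d$, we have $0\leq f(n)\leq|n|$, $|f(n+k)-f(n)|\leq|k|$, and
\begin{equation}\label{eq:height}
|n|\leq C\big(K^{d-1}(W+K^2)+K^df(n)\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
The first three properties follow by adding one step to a sequence. For \eqref{eq:height}, consider a sequence $(n_j)_{j\leq J}$ from $0$ to $n$ with cost $\ell$. Let $\tilde n_j$ be the sum of those steps $n_{i+1}-n_i$, $i<j$, that join neighbours. Then $|\tilde n_j-n_j|\leq\ell$. If the step $k=n_{j+1}-n_j$ joins neighbours, then
\[
|\Omega(k,\tilde n_j)|\leq|\Omega(k,n_j)|+2K\ell\leq W+2K\ell\,.
\]
Otherwise $\tilde n_{j+1}=\tilde n_j$. Hence $(\tilde n_j)$ is a $(K,W+2K\ell)$-chain starting at $0$, and Lemma \ref{lem:cluster} gives
\[
|n|\leq\ell+CK^{d-1}(W+2K\ell+K^2)\,.
\]
It remains to take the infimum over the sequences.
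\end{proof}

\begin{definition}[Norms based on the super-actions]
For $\rho\geq1$, let $F_\rho$ be the Fourier multiplier with symbol $F_\rho(n)=(\rho+f(n))^s$. If $\pi_{\mathscr C}$ denotes the projection onto the modes of a cluster $\mathscr C$, then
\[
\|F_\rho u\|_{L^2}^2=\sum_{\mathscr C}(\rho+f(\mathscr C))^{2s}\|\pi_{\mathscr C}u\|_{L^2}^2\,.
\]
\end{definition}

By Lemma \ref{lem:height}, the ratio $F_\rho(n+k)/F_\rho(n)$ lies between $(1+|k|/\rho)^{-s}$ and $(1+|k|/\rho)^s$. Therefore
\begin{equation}\label{eq:F}
\frac{F_\rho(n+k)}{F_\rho(n)}\leq(1+|k|)^s\,,\qquad
\Big|\frac{F_\rho(n+k)}{F_\rho(n)}-1\Big|\leq\frac s\rho(1+|k|)^{s+1}\,.
\end{equation}

\subsection{An algebra of time-dependent operators}\label{sec:alg}
For $m\in\N$, let $\mathcal B_m$ be the space of bounded continuous functions on $\R$ whose Fourier transform is supported in $[-m,m]$. It is a Banach space for the uniform norm. It is stable under complex conjugation, and $\mathcal B_m\mathcal B_{m'}\subset\mathcal B_{m+m'}$. By Bernstein's inequality, $\partial_t$ acts on $\mathcal B_m$ with norm at most $m$.

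A \emph{weight} is a function $w:\Z^d\times\N\to[1,\infty)$, even in $k$, such that $w(0,0)=1$ and, for some $c_w>0$,
\[
w(k+k',m+m')\leq w(k,m)w(k',m')\,,\qquad w(k,m)\geq c_w(1+|k|)^{s+2}\,.
\]

\begin{definition}
The space $\mathcal A_w$ consists of the families $B=(B_{k,m}(t,n))$, indexed by $k,n\in\Z^d$ and $m\in\N$, such that $B_{k,m}(\cdot,n)\in\mathcal B_m$ and
\[
\|B\|_w:=\sum_{k,m}w(k,m)\sup_{t,n}|B_{k,m}(t,n)|<\infty\,.
\]
Such a family represents the operators $B(t)$ given by
\[
B(t)\varphi_n=\sum_{k,m}B_{k,m}(t,n)\varphi_{n+k}\,.
\]
\end{definition}

With the operations
\begin{align*}
(BB')_{k,m}(t,n)&=\sum_{\substack{k_1+k_2=k\\m_1+m_2=m}}B_{k_1,m_1}(t,n+k_2)B'_{k_2,m_2}(t,n)\,,\\
(B^*)_{k,m}(t,n)&=\overline{B_{-k,m}(t,n+k)}\,,
\end{align*}
$\mathcal A_w$ is a unital Banach algebra with an isometric involution. The map $B\mapsto B(t)$ respects products and adjoints. Each term of $B(t)$ is a Fourier multiplier followed by a shift by $k$. Hence $B(t)$ is bounded on $H^\sigma$ for $0\leq\sigma\leq s+2$, and it is norm continuous in $t$. For the same reason, \eqref{eq:F} gives, uniformly in $\rho\geq1$,
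\begin{equation}\label{eq:act}
\|F_\rho B(t)u\|_{L^2}\leq C\|B\|_w\|F_\rho u\|_{L^2}\,.
\end{equation}

The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:pot}
Multiplication by $V$ is represented by a self-adjoint element of $\mathcal A_w$ in each of the following cases:
\begin{enumerate}
\item $V\in G^{\alpha,\beta}$ and $w(k,m)=\ex\mathrm{p}\big(c_0(|k|^{1/\alpha}+m^{1/\beta})\big)$, with $c_0>0$ small enough;
\item $V\in\mathcal C^r$ and $w(k,m)=(1+|k|)^N(1+m)^{r'}$, with $N\geq s+2$ and $0<r'<r$.
\end{enumerate}
\end{lemma}

\section{Interactions induced by the potential}\label{sec:int}
In this section $V$ is represented by $B=B^*\in\mathcal A_w$, and
\begin{equation}\label{eq:par}
b:=\max(1,\|B\|_w)\,,\qquad K\geq1\,,\qquad W\geq300\,b\,.
\end{equation}

\subsection{Decomposition of the interactions}
We split the triples $(k,m,n)$ into three sets:
\begin{itemize}
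\item {\it effective interactions:} $|k|\leq K$, $m\leq W/2$ and $|\Omega(k,n)|\leq W$;
\item {\it oscillating interactions:} $|k|\leq K$, $m\leq W/2$ and $|\Omega(k,n)|>W$;
\item {\it tail:} $|k|>K$ or $m>W/2$.
\end{itemize}
Let $\Pi_{\rm eff}$, $\Pi_{\rm osc}$ and $\Pi_{\rm tail}$ be the corresponding restrictions in $\mathcal A_w$. They have norm at most one. They commute with the involution because $\Omega(-k,n+k)=-\Omega(k,n)$. The size of the tail is measured by
\begin{equation}\label{eq:delta}
\delta(K,W):=\sup\Big\{\frac{(1+|k|)^{s+1}}{w(k,m)}\ :\ |k|>K\ \text{ or }\ m>W/2\Big\}\,.
\end{equation}

\subsection{The time oscillations}

\begin{lemma}[Normal form]\label{lem:nf}
There exist $X=-X^*$ and $G=G^*$ in $\mathcal A_w$ such that
\[
\|X\|_w\leq1\,,\qquad\|G\|_w\leq4b\,,\qquad\Pi_{\rm osc}G=0\,,
\]
with the following property. If $u\in C(\R;H^{s+2})$ solves \eqref{eq:ls}, then $v(t)=\e^{-X(t)}u(t)$ belongs to $C(\R;H^{s+2})\cap C^1(\R;H^s)$ and solves
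\begin{equation}\label{eq:v}
i\partial_tv=(H_0+G(t))v\,.
\end{equation}
\end{lemma}

\begin{proof}
\noindent{\bf Step 1: the homological equation.}
Let $Y=Y^*=\Pi_{\rm osc}Y$. For each oscillating triple, the equation
\[
\big(\Omega(k,n)-i\partial_t\big)X_{k,m}(\cdot,n)=Y_{k,m}(\cdot,n)
\]
has a unique solution in $\mathcal B_m$, given by a Neumann series. Indeed, $|\Omega(k,n)|>W$, while $\partial_t$ has norm at most $W/2$. We set the other components of $X$ to zero. This defines a real-linear map $Y\mapsto X=X[Y]$ with
\begin{equation}\label{eq:X}
\|X[Y]\|_w\leq\frac2W\|Y\|_w\,.
\end{equation}
Taking complex conjugates shows that $-X^*$ solves the same equations, so $X^*=-X$.

Only indices $m\leq W/2$ occur in $X$. Hence $t\mapsto X(t)$ is smooth with values in the bounded operators on $H^s$ and on $H^{s+2}$. On $C(\R;H^{s+2})\cap C^1(\R;H^s)$, the homological equation reads $[H_0-i\partial_t,X]=Y$. Differentiating $\e^{-\tau X}(H_0-i\partial_t)\e^{\tau X}$ in $\tau$, we obtain
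\begin{equation}\label{eq:conj}
\e^{-X}(H_0-i\partial_t+B)\e^X=H_0-i\partial_t+B+Y+Q(Y)\,,
\end{equation}
where
\[
Q(Y):=\big(\e^{-X}B\e^X-B\big)+\int_0^1\big(\e^{-\tau X}Y\e^{\tau X}-Y\big)\dd\tau
\]
is a self-adjoint element of $\mathcal A_w$.
\medskip

\noindent{\bf Step 2: the fixed point.}
Consider the closed set of elements $Y=Y^*=\Pi_{\rm osc}Y$ with $\|Y\|_w\leq2b$. On this set, $\|X[Y]\|_w\leq4b/W\leq1$. If $\|X\|_w,\|X'\|_w\leq1$, $\tau\in[0,1]$ and $Z\in\mathcal A_w$, then
\[
\|\e^{-\tau X}Z\e^{\tau X}-\e^{-\tau X'}Z\e^{\tau X'}\|_w\leq2\e^2\|Z\|_w\|X-X'\|_w\,.
\]
Therefore, for $X=X[Y]$ and $X'=X[Y']$, \eqref{eq:X} and \eqref{eq:par} give
\begin{align*}
\|Q(Y)-Q(Y')\|_w&\leq2\e^2\big(3b\|X-X'\|_w+\|X'\|_w\|Y-Y'\|_w\big)\\
&\leq\frac{20\e^2b}W\|Y-Y'\|_w\leq\frac12\|Y-Y'\|_w\,.
\end{align*}
Since $Q(0)=0$, the map $Y\mapsto-\Pi_{\rm osc}(B+Q(Y))$ is a contraction of our set into itself. For its fixed point, $G:=B+Y+Q(Y)$ satisfies $\Pi_{\rm osc}G=0$ and $\|G\|_w\leq4b$. Equation \eqref{eq:v} follows from \eqref{eq:conj}.
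\end{proof}

\subsection{The effective system and the tail}
The effective interactions are not small, and we make no attempt to describe the dynamics they generate. We use only that they conserve the super-actions, as in \cite{CS24}.

\begin{lemma}[Energy estimate]\label{lem:energy}
Let $v$ be as in Lemma \ref{lem:nf}. For all $\rho\geq1$ and $t\in\R$,
\[
\|F_\rho v(t)\|_{L^2}\leq\e^{4bs|t|\delta(K,W)/\rho}\,\|F_\rho v(0)\|_{L^2}\,.
\]
\end{lemma}

\begin{proof}
The operator $(\Pi_{\rm eff}G)(t)$ couples only neighbours. It therefore commutes with every $\pi_{\mathscr C}$, and hence with $F_\rho$. So does $H_0$. With $R=\Pi_{\rm tail}G$, the self-adjointness of $H_0$ and $G(t)$ gives
\[
\frac{\dd}{\dd t}\|F_\rho v\|_{L^2}^2=2\operatorname{Im}\big([F_\rho,R(t)]v,F_\rho v\big)_{L^2}\,.
\]
The operator $[F_\rho,R(t)]F_\rho^{-1}$ sends $\varphi_n$ to
\[
\sum_{k,m}\Big(\frac{F_\rho(n+k)}{F_\rho(n)}-1\Big)R_{k,m}(t,n)\varphi_{n+k}\,.
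\]
By \eqref{eq:F} and \eqref{eq:delta}, its norm on $L^2$ is at most
\[
\frac s\rho\sum_{k,m}(1+|k|)^{s+1}\sup_{t,n}|R_{k,m}(t,n)|\leq\frac s\rho\,\delta(K,W)\|G\|_w\,.
\]
Gronwall's lemma concludes the proof.
\end{proof}

\section{A priori bounds and maximal growth}\label{sec:upper}

\subsection{A priori bounds}
All our upper bounds follow from one estimate, in which the thresholds are still free.

\begin{proposition}\label{prop:apriori}
Let $V$ be represented by $B=B^*\in\mathcal A_w$. There exists $C>0$ such that, for all $K,W$ satisfying \eqref{eq:par} and all $t\in\R$,
\[
\|S_V(t)\|_{H^s\to H^s}\leq C\big(K^{d-1}(W+K^2)+K^d|t|\,\delta(K,W)\big)^s\,.
\]
\end{proposition}

\begin{proof}
By density we may assume that $u(0)\in H^{s+2}$. Fix $t$ and take $\rho=1+|t|\delta(K,W)$. We have $\|\e^{\pm X}\|_w\leq\e$. Hence \eqref{eq:act}, Lemma \ref{lem:energy} and the bound $f(n)\leq|n|$ give
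\[
\|F_\rho u(t)\|_{L^2}\leq C\|F_\rho u(0)\|_{L^2}\leq C\rho^s\|u(0)\|_{H^s}\,.
\]
On the other hand, \eqref{eq:height} gives
\[
\|u(t)\|_{H^s}\leq C\big(K^{d-1}(W+K^2)\big)^s\|u(t)\|_{L^2}+CK^{ds}\|F_\rho u(t)\|_{L^2}\,.
\]
The $L^2$-norm is conserved and $K^d\leq K^{d-1}(W+K^2)$, so the result follows.
\end{proof}

\subsection{Proof of the upper bounds}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Take the first weight of Lemma \ref{lem:pot}. Let $K=M^\alpha$ and $W=M^\beta$, with $M\geq300b$. We have $(1+|k|)^{s+1}\leq Cw(k,m)^{1/2}$, and $w\geq\e^{c_0M/2}$ on the tail. Hence
\[
\delta(K,W)\leq C\e^{-c_0M/4}\,.
\]
For $M=C_1\log(2+|t|)$ with $C_1$ large, we get $|t|\delta(K,W)\leq1$. Proposition \ref{prop:apriori} then gives the bound
\[
C\big(M^{(d-1)\alpha}(M^\beta+M^{2\alpha})\big)^s\leq CM^{\kappa s}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:finite}]
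Let $\eta>0$ and $0<r'<r$. Take the second weight of Lemma \ref{lem:pot}, with $N$ so large that $\eta(N-s-1)\geq1$. Then
\[
\delta(K,W)\leq C(K^{s+1-N}+W^{-r'})\,.
\]
Set $T=1+|t|$, $K=T^\eta$ and $W=300b\,T^{1/(r'+1)}$, so that $T\delta(K,W)\leq CW$. Proposition \ref{prop:apriori} gives
\[
\|S_V(t)\|_{H^s\to H^s}\leq CT^{(\frac1{r'+1}+(d+1)\eta)s}\,.
\]
It remains to take $\eta$ small and $r'$ close to $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hartree}]
Since $\Phi$ is bounded, the conservation of mass and energy shows that $u$ is bounded in $H^1$ and that $V:=\Phi*|u|^2$ is bounded. Let $\varrho_k=\sum_nu_{n+k}\overline{u_n}$ be the Fourier coefficients of $|u|^2$. As $V$ is real,
\begin{align*}
\varrho_k'&=-i\sum_n\Omega(k,n)u_{n+k}\overline{u_n}\,,\\
\varrho_k''&=-\sum_n\Omega(k,n)^2u_{n+k}\overline{u_n}-\sum_n\Omega(k,n)\big((Vu)_{n+k}\overline{u_n}-u_{n+k}\overline{(Vu)_n}\big)\,.
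\end{align*}
We have $|\Omega(k,n)|\leq|k|(|n|+|n+k|)$. So $\varrho_k$, $\varrho_k'$ and $\varrho_k''$ are continuous and are $O((1+|k|)^4)$, uniformly in time. The Fourier coefficients of $\Phi$ decay rapidly, hence $V\in\mathcal C^2$. Since $u(t)=S_V(t)u(0)$, Theorem \ref{thm:finite} gives the first claim. For smooth data, we interpolate between $H^1$ and $H^{s'}$ and take $s'$ large.
\end{proof}

\section{Growing solutions}\label{sec:lower}

\subsection{Long chains}
We show that Lemma \ref{lem:cluster} is sharp when $W\geq K^2$. The chain first accumulates energy inside a lattice hyperplane, and then spends it in one jump to the next hyperplane.

\begin{lemma}\label{lem:chain}
There exist $C=C(d,\A)$ and points $p_N\in\Z^{d-1}\times\{N\}$, $N\in\N$, with $p_0=0$ and the following property. If $1\leq K\leq W$ and $N+1\leq K^{d-1}W$, then $p_N$ and $p_{N+1}$ are joined by a $(CK,CW)$-chain contained in $\Z^{d-1}\times\{N,N+1\}$.
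\end{lemma}

\begin{proof}
Let $e_1,\dots,e_d$ be the canonical basis and $\Lambda_j=\Z e_1+\dots+\Z e_j$. Let $P_j$ be the orthogonal projection onto the span of $\Lambda_j$, with $P_0=0$. We write $\xi^{(1)},\dots,\xi^{(d)}$ for the coordinates of $\xi$ in the orthonormal basis obtained from $(e_j)$ by the Gram--Schmidt process. Thus $h_j:=e_j^{(j)}>0$, and $e_j^{(i)}=0$ for $i>j$.

Let $R_0=1+\sum_i|e_i|$. Every coset of $\Lambda_j$ in $\R^d$ contains a point $\xi$ with $|P_j\xi|\leq R_0$. We prove the following claim by induction on $j\in\{1,\dots,d\}$.
\medskip

\noindent{\it Claim. There exists $C_j$ with the following property. Let $1\leq K\leq W$, and let $\xi,\xi'\in\R^d$ satisfy
\[
\xi-\xi'\in\Lambda_j\,,\qquad|P_{j-1}\xi|,\,|P_{j-1}\xi'|\leq R_0\,,\qquad|\xi^{(j)}|,\,|\xi'^{(j)}|\leq K^{j-1}W\,.
\]
Then they are joined by a $(C_jK,C_jW)$-chain in $\xi+\Lambda_j$, along which the $j$-th coordinate stays between $\xi^{(j)}$ and $\xi'^{(j)}$.}
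\medskip

For $j=1$ we use the steps $\pm e_1$, each of which changes $|\cdot|^2$ by at most $2h_1W$.

Let $j\geq2$. In each coset of $\Lambda_{j-1}$ lying between $\xi$ and $\xi'$, insert a point with $|P_{j-1}\cdot|\leq R_0$. This reduces the claim to two cases.
\medskip

\noindent{$\bullet$ \bf Case 1:} $\xi'^{(j)}=\xi^{(j)}$. We apply the claim at rank $j-1$, with $R_0W$ in place of $W$.
\medskip

\noindent{$\bullet$ \bf Case 2:} $\xi'^{(j)}=\xi^{(j)}+h_j$. Set $h=h_{j-1}$ and
\[
\Theta:=(\xi'^{(j)})^2-(\xi^{(j)})^2\,,\qquad\text{so that}\quad|\Theta|\leq2h_jK^{j-1}W\,.
\]
Choose $q\in\xi^{(j-1)}-\xi'^{(j-1)}+h\Z$ with $K\leq q<K+h$. Then choose $y\in\xi^{(j-1)}+h\Z$ with
\[
\Big|y-\frac{\Theta+q^2}{2q}\Big|\leq h\,.
\]
There exist $\eta\in\xi+\Lambda_{j-1}$ and $\eta'\in\xi'+\Lambda_{j-1}$ such that
\[
\eta^{(j-1)}=y\,,\qquad\eta'^{(j-1)}=y-q\,,\qquad|P_{j-2}\eta|,\,|P_{j-2}\eta'|\leq R_0\,.
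\]
These two points are $(CK,CW)$-neighbours. Indeed, $|\eta-\eta'|\leq h_j+q+2R_0\leq CK$, and
\[
\big||\eta'|^2-|\eta|^2\big|\leq|\Theta+q^2-2qy|+R_0^2\leq2qh+R_0^2\leq CW\,.
\]
Moreover, $|y|+|y-q|\leq C(K^{j-2}W+K)\leq C'K^{j-2}W$, where we may assume $C'\geq R_0$. The claim at rank $j-1$, with $C'W$ in place of $W$, joins $\xi$ to $\eta$ and $\eta'$ to $\xi'$. This proves the claim.
\medskip

Finally, choose $p_N\in\Z^{d-1}\times\{N\}$ with $|P_{d-1}p_N|\leq R_0$ and $p_0=0$. Since $p_N^{(d)}=Nh_d$, the lemma follows from the claim at rank $d$, with $\max(1,h_d)W$ in place of $W$.
\end{proof}

\begin{remark}
Lemmas \ref{lem:cluster} and \ref{lem:chain} locate the best separation exponent $c(d)$ of \cite{Bou98,BM19} in $[\frac1{d+1},\frac1d]$. To see this, join $n$ and $n'$ when
\[
|n-n'|+\big||n|^2-|n'|^2\big|\leq(|n|+|n'|)^c\,.
\]
If $c<\frac1{d+1}$, a path that starts at a large $n$ stays within $O(|n|^{c(d+1)})=o(|n|)$ of it, so the distant components are dyadic. If $c>\frac1d$, Lemma \ref{lem:chain} with $K=W=(N+1)^{1/d}$ produces an unbounded component.
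\end{remark}

\subsection{Transport along a chain}
Let $(n_j)_{j\geq0}$ be a sequence in $\Z^d$ with $n_0=0$ and $k_j:=n_{j+1}-n_j\neq0$. Let $\Omega_j=\Omega(k_j,n_j)$. Given numbers $\epsilon_j\in(0,\frac12]$, we set
\[
L_j=\epsilon_j^{-1}\sqrt{2\log(1/\epsilon_j)}\,,\qquad T_0=0\,,\qquad T_{j+1}=T_j+2L_j\,,\qquad I_j=[T_j,T_{j+1}]\,.
\]
Let $g(\tau)=\frac{\sqrt\pi}2\e^{-\tau^2}$, whose integral is $\frac\pi2$. We define
\begin{equation}\label{eq:pulses}
a_j(t)=\epsilon_jg\big(\epsilon_j(t-T_j-L_j)\big)\,,\qquad V(t,x)=\sum_{j\geq0}2a_j(t)\cos(k_j\cdot x-\Omega_jt)\,.
\end{equation}

\begin{lemma}\label{lem:steer}
There exists $c_*=c_*(d,\A)>0$ such that, if $\sum_j\epsilon_j\leq c_*$, the solution of \eqref{eq:ls} with $u(0)=1$ satisfies
\[
|u_{n_j}(t)|^2+|u_{n_{j+1}}(t)|^2\geq\frac14\qquad\text{for all }j\geq0\text{ and }t\in I_j\,.
\]
\end{lemma}

\begin{proof}
The profile $\psi=\e^{itH_0}u$ solves $i\partial_t\psi=\sum_j\mathcal V_j(t)\psi$, where
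\[
\mathcal V_j(t)=2a_j(t)\,\e^{itH_0}\cos(k_j\cdot x-\Omega_jt)\,\e^{-itH_0}
\]
is self-adjoint on $L^2$, with norm at most $2a_j(t)$. Let $\omega_j=2|k_j|^2$, which is bounded below by a positive constant. A direct computation gives
\begin{align*}
\mathcal V_j\varphi_{n_j}&=a_j\big(\varphi_{n_{j+1}}+\e^{i\omega_jt}\varphi_{n_j-k_j}\big)\,,\\
\mathcal V_j\varphi_{n_{j+1}}&=a_j\big(\varphi_{n_j}+\e^{i\omega_jt}\varphi_{n_{j+1}+k_j}\big)\,.
\end{align*}
Set $\theta_j(t)=\int_{-\infty}^ta_j$ and
\begin{align*}
z_j&=\cos\theta_j\,\varphi_{n_j}-i\sin\theta_j\,\varphi_{n_{j+1}}\,,\\
y_j&=\cos\theta_j\,\varphi_{n_j-k_j}-i\sin\theta_j\,\varphi_{n_{j+1}+k_j}\,.
\end{align*}
Then $(i\partial_t-\mathcal V_j)z_j=-a_j\e^{i\omega_jt}y_j$. The corrected function $\tilde z_j=z_j-\omega_j^{-1}a_j\e^{i\omega_jt}y_j$ satisfies $\|\tilde z_j-z_j\|_{L^2}\leq C\epsilon_j$ and
\begin{equation}\label{eq:err1}
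\int_\R\|(i\partial_t-\mathcal V_j)\tilde z_j\|_{L^2}\dd t\leq C\int_\R(|a_j'|+a_j^2)\dd t\leq C\epsilon_j\,.
\end{equation}

By the choice of $L_j$, we have $\int_{\R\setminus I_j}a_j\leq C\epsilon_j$. This has two consequences. First, the pulses hardly overlap:
\begin{equation}\label{eq:err2}
\sum_j\int_{I_j}\sum_{l\neq j}\|\mathcal V_l\tilde z_j\|_{L^2}\dd t\leq C\sum_l\epsilon_l\,.
\end{equation}
Second, $\theta_j(T_j)=O(\epsilon_j)$ and $\theta_j(T_{j+1})=\frac\pi2+O(\epsilon_j)$, so that
\begin{equation}\label{eq:err3}
\|\tilde z_j(T_j)-\varphi_{n_j}\|_{L^2}+\|\tilde z_j(T_{j+1})+i\varphi_{n_{j+1}}\|_{L^2}\leq C\epsilon_j\,.
\end{equation}
The flow is unitary. Applying Duhamel's formula on $I_0,\dots,I_j$ and adding the errors \eqref{eq:err1}--\eqref{eq:err3}, we find
\[
\|\psi(t)-(-i)^jz_j(t)\|_{L^2}\leq C\sum_l\epsilon_l\,,\qquad t\in I_j\,.
\]
This is at most $\frac12$ if $c_*$ is small. Since $z_j$ is a unit vector carried by the modes $n_j$ and $n_{j+1}$, the lemma follows.
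\end{proof}

\subsection{Proof of the lower bounds}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\kappa_0=(d-1)\alpha+\beta$.
\medskip

\noindent{\bf Step 1: the path.}
For $N\in\N$, let $M_N=(N+1)^{1/\kappa_0}$. We apply Lemma \ref{lem:chain} with $K=M_N^\alpha$ and $W=M_N^\beta$, and remove the loops from the resulting chain. By Lemma \ref{lem:cluster}, its number of points is then bounded by a constant times a fixed power of $M_N$.

We concatenate these chains into a sequence $(n_j)_{j\geq0}$, and set $\mu_j=M_N$ when the $j$-th step belongs to the $N$-th chain. The sequence $(\mu_j)$ is nondecreasing and $\mu_j\geq1$. For some $p>0$, we have
\begin{gather}
|k_j|\leq C\mu_j^\alpha\,,\qquad|\Omega_j|\leq C\mu_j^\beta\,,\qquad j+1\leq C\mu_j^p\,,\label{eq:path1}\\
1+\min(|n_j|,|n_{j+1}|)\geq c\mu_j^{\kappa_0}\,.\label{eq:path2}
\end{gather}
In particular, $\sum_j\e^{-\mu_j}<\infty$. We define $V$ by \eqref{eq:pulses} with $\epsilon_j=\eta\e^{-2\mu_j}$, where $\eta>0$ is small enough for Lemma \ref{lem:steer} to apply.
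\medskip

\noindent{\bf Step 2: regularity of the potential.}
Cauchy's estimates give $\|g^{(i)}\|_{L^\infty}\leq C\,i!$. By \eqref{eq:path1} and the Leibniz rule, the derivative $\partial_t^l\partial_x^\gamma$ of the $j$-th term of $V$ is bounded by
\[
C\epsilon_j(l+C\mu_j^\beta)^l(C\mu_j^\alpha)^{|\gamma|}\,.
\]
We have $l^l\leq\e^l\,l!$. The inequality $x^l\leq l!\,\e^x$ at $x=\mu/(2\beta)$ gives
\[
\mu^{\beta l}\leq(2\beta)^{\beta l}(l!)^\beta\e^{\mu/2}\,,
\]
and the same holds with $(\alpha,|\gamma|)$ in place of $(\beta,l)$. Hence
\[
\|\partial_t^l\partial_x^\gamma V\|_{L^\infty}\leq\eta\,C^{l+|\gamma|+1}(l!)^\beta(|\gamma|!)^\alpha\sum_j\e^{-\mu_j}\,,
\]
so $V\in G^{\alpha,\beta}$. The series \eqref{eq:pulses} converges uniformly and each of its terms tends to zero as $t\to\infty$. The same is therefore true of $V$.
\medskip

\noindent{\bf Step 3: growth.}
Let $t\in I_j$. Since $L_i\leq2\epsilon_j^{-2}$ for $i\leq j$, we have
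\[
t\leq4(j+1)\epsilon_j^{-2}\leq C_\eta\e^{5\mu_j}\,,
\]
and therefore $\mu_j\geq c\log(2+t)$. Lemma \ref{lem:steer} and \eqref{eq:path2} give
\[
\|u(t)\|_{H^s}\geq\tfrac12(c\mu_j^{\kappa_0})^s\geq c_s\big(\log(2+t)\big)^{\kappa_0s}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:finite}]
Take $n_j=je_1$, so that $k_j=e_1$ and $|\Omega_j|\leq C(j+1)$. Let
\[
\epsilon_j=\eta(j+1)^{-r}\big(\log(j+2)\big)^{-2}\,,
\]
with $\eta$ small enough for Lemma \ref{lem:steer} to apply.

We have $|g^{(i)}(\tau)|\leq C\e^{-\tau^2/2}$ for $i\leq r$. For $l\leq r$, the derivative $\partial_t^l\partial_x^\gamma$ of the $j$-th term of \eqref{eq:pulses} is therefore bounded by $C$ on $I_j$ and by $C\epsilon_j$ outside $I_j$. Hence $V\in\mathcal C^r$.

For $t\in I_j$, we have $t\leq C(j+1)^{r+1}(\log(j+2))^3$. On the other hand, Lemma \ref{lem:steer} gives $\|u(t)\|_{H^s}\geq c(j+1)^s$. The claim follows.
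\end{proof}

\appendix

\section{Decomposition of the potential}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:pot}]
Let $\chi$ be a real even Schwartz function on $\R$ whose Fourier transform is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. Set $\chi_m=m\chi(m\,\cdot)$. Let $\zeta$ be a function whose Fourier transform is smooth and equals $(i\tau)^{-1}$ for $|\tau|\geq\frac14$. Since $\widehat\zeta\in H^1(\R)$, we have $\zeta\in L^1(\R)$.

If $h$ has $j$ bounded derivatives, then
\[
h-\chi*h=(\delta_0-\chi)*\zeta^{*j}*h^{(j)}\,.
\]
After rescaling we obtain, with $C$ independent of $j$,
\begin{equation}\label{eq:jackson}
\|h-\chi_m*h\|_{L^\infty}\leq C^{j+1}m^{-j}\|h^{(j)}\|_{L^\infty}\,.
\end{equation}

Write $V=\sum_kV_k(t)\varphi_k$. We define, independently of $n$,
\[
B_{k,1}=\chi_1*V_k\,,\qquad B_{k,m}=(\chi_m-\chi_{m/2})*V_k\quad\text{for }m=2,4,8,\dots,
\]
and $B_{k,m}=0$ for the other values of $m$. Then $B_{k,m}\in\mathcal B_m$ and $\sum_mB_{k,m}=V_k$. Since $V$ and $\chi$ are real, $B^*=B$.

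If $V\in\mathcal C^r$, then \eqref{eq:jackson} and integration by parts in $x$ give
\[
\|B_{k,m}\|_{L^\infty}\leq C_{N'}(1+|k|)^{-N'}m^{-r}\qquad\text{for every }N'\,.
\]
As $m$ is dyadic and $r'<r$, we get $\|B\|_w<\infty$.

If $V\in G^{\alpha,\beta}$, the same two tools give, for all $j\in\N$,
\[
\|B_{k,m}\|_{L^\infty}\leq C^{j+1}\min\big((j!)^\beta m^{-j},\ (j!)^\alpha(1+|k|)^{-j}\big)\,.
\]
We choose $j=\lfloor(m/(\e C))^{1/\beta}\rfloor$ in the first bound and $j=\lfloor((1+|k|)/(\e C))^{1/\alpha}\rfloor$ in the second. The geometric mean of the two results is
\[
\|B_{k,m}\|_{L^\infty}\leq C\e^{-c(|k|^{1/\alpha}+m^{1/\beta})}\,.
\]
Hence $\|B\|_w<\infty$ as soon as $c_0<c$.
\end{proof}

\end{document}
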